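\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Carapoints and peak sets]{Carapoints, operator Lipschitz curves and peak sets of the polydisc}
\author{Claude}
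\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the structure of the set of points of the torus at which a function in the Schur class satisfies Carath\'eodory's condition. On the bidisc there is an angular gradient at all but countably many of these points. Their level sets are exactly the countable unions of coordinate circles and decreasing operator Lipschitz graphs, and they carry the one-dimensional parts of the associated Nevanlinna measures. We deduce a geometric characterization of the peak sets of $\sigma$-finite length for the polydisc algebra in every dimension, and a sharp Fatou theorem along Lipschitz curves. The criterion is the summability of the first powers of Jones' $\beta$-numbers. In particular, the graph of an orientation-preserving $C^1$ diffeomorphism of the circle can be a peak set for the bidisc algebra.
\end{abstract}

\maketitle

\section{Introduction}

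We answer three questions about the boundary behavior of bounded analytic functions on the polydisc $\D^d$. The first asks how often Carath\'eodory's theorem on angular derivatives can fail. The second asks what takes the place of the atoms in Nevanlinna's integral representation. The answers lead to a solution of the third, which is to describe geometrically the peak sets of finite length.

A point $\tau\in\T^d$ is a \emph{carapoint} of an analytic function $\ph:\D^d\to\D$ if
\[
\liminf_{\la\to\tau}\frac{1-|\ph(\la)|}{1-\|\la\|_\infty}<\infty .
\]
When $d=1$ this condition forces $\ph$ to have an angular derivative. When $d=2$ it does not force an angular gradient: the function
\[
\ph(\la)=\frac{\la_1+\la_2-2\la_1\la_2}{2-\la_1-\la_2}
\]
has a carapoint at $(1,1)$, where its directional derivative is a nonlinear function of the direction. Agler, McCarthy and Young \cite{AMY} encoded this derivative in a \emph{slope function}, and Agler, Tully-Doyle and Young \cite{ATY} found all possible slope functions. This work and its sequels, such as \cite{MP,AELY}, treat one carapoint at a time. A general function may have uncountably many carapoints, none of them a point of continuity. We show that on the bidisc \emph{an angular gradient exists at all but countably many carapoints}, and that every countable set is the exceptional set of some function. In $d$ variables the exceptional set lies on countably many Lipschitz graphs of codimension two (Theorems \ref{exceptional} and \ref{prescribe}).

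For the second question, let $Z_\omega(\ph)$ be the set of carapoints in $\T^d$ at which $\ph$ has nontangential limit $\omega\in\T$. Let $\sigma_\omega$ be the positive measure on $\T^d$ whose Poisson integral is
\begin{equation}\label{clark}
\frac{1-|\ph|^2}{|\omega-\ph|^2}.
\end{equation}
These are the \emph{Clark measures} of $\ph$. They are the polydisc form of the measures in Nevanlinna's formula for the Pick class. In one variable $Z_\omega(\ph)$ is the set of atoms of $\sigma_\omega$, and it can be any countable set. In several variables $\sigma_\omega$ has no atoms. It has been computed for rational inner functions \cite{BCS,ABBCS}, and restrictions on its support are known in general \cite{Berg}. We prove that for every $\ph$ the $(d-1)$-dimensional part of $\sigma_\omega$ is surface measure on $Z_\omega(\ph)$, weighted by a constant times $1/|\nabla\ph|$ (Theorem \ref{measure}). For $d=2$ we use Hilbert space models to find all the sets $Z_\omega(\ph)$. They are \emph{exactly the countable unions of coordinate circles and decreasing operator Lipschitz graphs} (Theorem \ref{levelsets}).

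The third question concerns the polydisc algebra $A(\D^d)$. A compact set $K\subset\T^d$ is a \emph{peak set} if some $p\in A(\D^d)$ equals $1$ on $K$ and has smaller modulus elsewhere on the closed polydisc. These sets are also the zero sets and the interpolation sets of $A(\D^d)$ in $\T^d$. For $d=1$ they are the compact sets of length zero. For $d\geq2$ there is a sufficient condition of Forelli in terms of coverings by strips \cite[Chapter 6]{Rud}, and smooth submanifolds have been studied through the position of their tangent spaces relative to the positive cone \cite{Sae}. A smooth curve along which all the coordinates increase is never a peak set.

Our main result shows that tangent directions do not decide the matter, even for $C^1$ curves, and identifies the quantity that does. For a Lipschitz function $\ga$ on $\R$ put
\begin{equation}\label{defJ}
\beta_\ga(s,r)=\inf_{\ell\text{ affine}}\frac1{r^2}\int_{s-r}^{s+r}|\ga-\ell|,
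\qquad
J_\ga(s)=\int_0^1\beta_\ga(s,r)\,\frac{dr}r .
\end{equation}
These are the numbers of Dorronsoro \cite{Dor} and Jones \cite{Jon}. The corresponding integral of $\beta_\ga^2$ is finite almost everywhere, but $J_\ga$ need not be. We prove that \emph{a compact set of $\sigma$-finite length is a peak set if and only if, on every ascending Lipschitz curve $\ga$, it meets the part where $J_\ga<\infty$ in a set of length zero} (Theorem \ref{peak}; ascending curves are defined in Definition \ref{ascending}). The same condition determines, up to a null set, where bounded analytic functions have limits along such a curve (Theorem \ref{fatou} and Corollary \ref{nofatou}). The description of $Z_\omega(\ph)$ is confined to two variables, but it suffices for these results in every dimension. We do not characterize peak sets whose length is not $\sigma$-finite.

Section \ref{prelim} fixes notation for slope functions. Sections \ref{gradients} and \ref{discrete} treat the exceptional carapoints and the Clark measures. Section \ref{models} describes the level sets in two variables. In Section \ref{dini} we convert the operator Lipschitz condition into the condition $J_\ga<\infty$, and in Section \ref{peaksets} we apply the result to limits along curves and to peak sets.

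\section{Carapoints and slope functions}\label{prelim}

Let $\Pi$ be the upper halfplane, let $\one=(1,\dots,1)$ and write $e^{iz}=(e^{iz_1},\dots,e^{iz_d})$. We give $\T^d$ the metric for which $x\mapsto e^{ix}$ is a local isometry, and we denote Hausdorff measure by $\HH^k$. A $k$-dimensional Lipschitz graph in $\T^d$ is the image of a Lipschitz graph over a $k$-plane in $\R^d$; for $k=0$ it is a point. The letters $C$ and $c$ stand for positive constants which may change from line to line.

Throughout, $\ph:\D^d\to\D$ is analytic, and for $z\in\Pi^d$ and $\omega\in\T$ we put
\[
\Phi(z)=\ph(e^{iz}),\qquad H_\omega(z)=i\,\frac{\omega+\Phi(z)}{\omega-\Phi(z)} .
\]
Julia's lemma for the polydisc \cite{Aba} shows that at a carapoint $\tau$ the function $\ph$ has a nontangential limit $\omega\in\T$, and that
\begin{equation}\label{julia}
\frac{|\omega-\ph(t\tau)|^2}{1-|\ph(t\tau)|^2}\leq C(1-t),\qquad 0<t<1 .
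\end{equation}
The following consequence of the one-variable theory is elementary; compare \cite{Aba,AMY,AELY}.

\begin{lemma}\label{residue}
Let $H$ be analytic on $\Pi^d$ with $\im H\geq0$, and let $x\in\R^d$. Then $r\im H(x+ir\one)$ is a nondecreasing function of $r>0$, and
\[
R_x(z)=\lim_{r\to0+}rH(x+rz)
\]
exists locally uniformly on $\Pi^d$. Either $R_x\equiv0$ or $\im R_x>0$ everywhere.

If $H=H_\omega$, then $R_x\not\equiv0$ if and only if $e^{ix}\in Z_\omega(\ph)$, and in this case
\begin{equation}\label{slope}
L_x(z):=\lim_{r\to0+}\frac{\Phi(x+rz)-\omega}{ir\omega}=-\frac2{R_x(z)}
\end{equation}
locally uniformly on $\Pi^d$.
\end{lemma}

\begin{proof}
For $y\in(0,\infty)^d$ apply Nevanlinna's formula to the function $\zeta\mapsto H(x+\zeta y)$ on $\Pi$. It shows that $r\im H(x+iry)$ is nondecreasing and that $rH(x+iry)$ has a finite limit as $r\to0+$. The functions $rH(x+rz)$, $0<r<1$, have nonnegative imaginary part and are bounded at $z=i\one$, so they are locally bounded. They converge on the uniqueness set $i(0,\infty)^d$, and hence on $\Pi^d$. The limit is positively homogeneous of degree $-1$. If it is not zero it is therefore nonconstant, and so has positive imaginary part.

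Let $H=H_\omega$. If $e^{ix}\in Z_\omega(\ph)$, then $\im R_x(i\one)>0$ by \eqref{julia}. If $R_x\not\equiv0$, then the identity $\Phi-\omega=-2i\omega/(H+i)$ gives \eqref{slope}. The choice $z=i\one$ then shows that $e^{ix}\in Z_\omega(\ph)$.
\end{proof}

We call $R_x$ the \emph{residue} of $H$ and $L_x$ the \emph{slope} of $\ph$ at $\tau=e^{ix}$. For $d=2$, the slope function $h$ of \cite{ATY} is given by $L_x(z)=-z_2h(z_2/z_1)$. The function $\ph$ has an \emph{angular gradient} at $\tau$ if
\[
\ph(\la)=\omega+\nabla\ph(\tau)\cdot(\la-\tau)+o(|\la-\tau|)
\]
as $\la\to\tau$ nontangentially. By \eqref{slope} this happens exactly when $L_x$ is linear. In that case $L_x(z)=a\cdot z$ with $a_j=|\partial_j\ph(\tau)|$.

\section{Carapoints without an angular gradient}\label{gradients}

A function that is homogeneous about two points is invariant along the line joining them. The next lemma exploits this fact in the manner of the stratification arguments of Federer and Almgren; see \cite{Whi}.

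\begin{lemma}\label{strata}
Let $F:\Pi^d\to\C^N$ be analytic. Let $X$ be a set of points $x\in\R^d$ at which $F_x(z)=\lim_{r\to0+}rF(x+rz)$ exists locally uniformly, and put
\[
V_x=\{v\in\R^d:\partial_vF_x\equiv0\}.
\]
For $k<d$ the set $\{x\in X:\dim V_x=k\}$ is covered by countably many $k$-dimensional Lipschitz graphs.
\end{lemma}

\begin{proof}
Fix a closed ball $\Delta\subset\Pi^d$ and let $\Delta^*=\{z+v:z\in\Delta,\ v\in\R^d,\ |v|\leq1\}$. If $F_x(z+v)=F_x(z)$ on $\Delta$, then the same holds on $\Pi^d$. By homogeneity $F_x(z+tv)=F_x(z)$ for all $t>0$, and so $v\in V_x$.

Let $\dim V_x=k$. From a fixed countable dense family of $k$-planes choose $V$ such that $\dist(v,V)<\frac12$ for all unit vectors $v\in V_x$. By compactness there is a rational $\eps>0$ such that
\begin{equation}\label{noninv}
\max_{z\in\Delta}|F_x(z+v)-F_x(z)|>4\eps\qquad\text{if }|v|=1\text{ and }\dist(v,V)\geq\tfrac12 .
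\end{equation}
Next choose $p$ from a fixed countable dense subset of $C(\Delta^*,\C^N)$, and a rational $\rho>0$, such that
\[
|rF(x+rz)-p(z)|\leq\eps\qquad\text{for }z\in\Delta^*,\ 0<r<\rho .
\]
There are countably many possible data $(V,\eps,p,\rho)$.

Suppose that $x$ and $x+rv$ have the same data, where $|v|=1$ and $0<r<\rho$. For $z\in\Delta$ the vector $rF(x+rv+rz)$ is within $\eps$ of both $p(z+v)$ and $p(z)$. Hence $|F_x(z+v)-F_x(z)|\leq4\eps$, and \eqref{noninv} gives $\dist(v,V)<\frac12$. Thus a set of points with the same data and of diameter less than $\rho$ lies on a Lipschitz graph over $V$.
\end{proof}

\begin{theorem}\label{exceptional}
Let $d\geq2$ and let $\ph:\D^d\to\D$ be analytic.
\begin{enumerate}
\item The carapoints in $\T^d$ at which $\ph$ has no angular gradient lie on countably many Lipschitz graphs of dimension at most $d-2$. For $d=2$ they form a countable set.
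\item Each set $Z_\omega(\ph)$ lies on countably many Lipschitz graphs of dimension at most $d-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (2), apply Lemma \ref{strata} to $F=H_\omega$. A nonzero residue is nonconstant, so $\dim V_x\leq d-1$.

For (1), apply the lemma to the Hessian $F=\nabla^2\Phi$. At a carapoint with value $\omega$, equation \eqref{slope} gives $F_x=i\omega\nabla^2L_x$. If $v\in V_x$, then $\partial_vL_x$ is affine and homogeneous of degree zero. It is therefore constant, so that $\nabla^2L_x(z)v=0$. Euler's identity gives $\nabla^2L_x(z)z=0$ as well. If $\dim V_x\geq d-1$, it follows that $\nabla^2L_x$ vanishes off a complex hyperplane, and so $L_x$ is linear. Hence $\dim V_x\leq d-2$ at every carapoint without an angular gradient.
\end{proof}

The bound $d-2$ is attained by the example in the introduction, regarded as a function of $d$ variables. In two variables there is a full converse.

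\begin{theorem}\label{prescribe}
Let $(\tau^n)$ be a finite or infinite sequence of distinct points of $\T^2$. Let $L_n$ be analytic and positively homogeneous of degree one on $\Pi^2$, with $\im L_n(z)\geq c_n\im(z_1+z_2)$ for some $c_n>0$. There is an analytic $\ph:\D^2\to\D$ whose carapoints in $\T^2$ are exactly the $\tau^n$, and whose slope at $\tau^n$ is a positive multiple of $L_n$.

In particular, every countable subset of $\T^2$ is the exceptional set in Theorem {\rm\ref{exceptional}(1)} for some $\ph$.
\end{theorem}

\begin{proof}
Put
\[
f_n(\la)=\frac{-2}{L_n\big(i(1-\overline{\tau^n_1}\la_1),\,i(1-\overline{\tau^n_2}\la_2)\big)} .
\]
This function has positive imaginary part on $\D^2$ and is bounded near every point of $\T^2$ other than $\tau^n$. The residue of $f_n(e^{iz})$ is thus zero at those points, and it is $-2/L_n$ at $\tau^n$.

Choose $\eps_n>0$ with $\sum\eps_n|f_n(0)|<\infty$. By the Schwarz lemma the series $f=i+\sum\eps_nf_n$ converges locally uniformly. For $r\leq1$ we have
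\[
r\im f_n(e^{i(x+ir\one)})\leq\im f_n(e^{i(x+i\one)})\leq C|f_n(0)| .
\]
By dominated convergence and Lemma \ref{residue}, the sum of all the terms that have residue zero at a given point again has residue zero there. Hence $f(e^{iz})$ has residue $-2\eps_n/L_n$ at $\tau^n$ and residue zero elsewhere.

Let $\ph=(f-i)/(f+i)$. Since $\im f\geq1$, the only possible unimodular boundary value of $\ph$ is $1$. Lemma \ref{residue} now gives the first assertion. For the second, take $L_n=z_1+z_2+z_1z_2/(z_1+z_2)$.
\end{proof}

\section{The discrete part of a Clark measure}\label{discrete}

In one variable $\sigma_\omega(\{\tau\})=1/|\ph'(\tau)|$ for $\tau\in Z_\omega(\ph)$, and there are no other atoms. Here is the corresponding statement for the polydisc.

\begin{theorem}\label{measure}
Let $d\geq2$, let $\ph:\D^d\to\D$ be analytic and let $\omega\in\T$. For every Borel set $E\subset\T^d$ of $\sigma$-finite $\HH^{d-1}$-measure,
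\begin{equation}\label{formula}
\sigma_\omega(E)=\frac1{(2\pi)^{d-1}}\int_{E\cap Z_\omega(\ph)}\frac{d\HH^{d-1}}{|\nabla\ph|}.
\end{equation}
\end{theorem}

The set $Z_\omega(\ph)$ is $\sigma$-compact by the monotonicity in Lemma \ref{residue}. The integrand is defined and positive $\HH^{d-1}$-almost everywhere on it by Theorem \ref{exceptional}.

\begin{proof}
Let $\mu$ be the periodic lift of $(2\pi)^d\sigma_\omega$ to $\R^d$. Then
\[
\im H_\omega(z)=\int P_z\,d\mu,\qquad\text{where}\quad P_z(t)=\prod_{j=1}^d\frac{\im z_j}{\pi|t_j-z_j|^2}.
\]
It follows that
\begin{equation}\label{density}
r^{1-d}\mu(B(x,r))\leq Cr\im H_\omega(x+ir\one).
\end{equation}
The right side is bounded for $r\leq1$, uniformly in $x$, so $\mu\ll\HH^{d-1}$. It tends to zero with $r$ when $e^{ix}\notin Z_\omega(\ph)$. By the density theorem \cite[Theorem 6.9]{Mat}, $\sigma_\omega(E\setminus Z_\omega(\ph))=0$.

Now let $e^{ix}\in Z_\omega(\ph)$ be a point with linear slope $L_x(z)=a\cdot z$, and put $\mu_r(S)=r^{1-d}\mu(x+rS)$. Then
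\begin{equation}\label{tangent}
\int P_z\,d\mu_r=r\im H_\omega(x+rz)\longrightarrow\im\frac{-2}{a\cdot z}=\int P_z\,d\mu_0,
\end{equation}
where $\mu_0$ is $2\pi/|a|$ times $\HH^{d-1}$ on the hyperplane $a^\perp$. The last equality holds because $t\mapsto a\cdot t$ carries the measure $P_z\,dt$ to the one-variable Poisson measure of the point $a\cdot z$.

Linear combinations of the functions $P_z/P_{i\one}$ approximate every continuous function of compact support uniformly, since a Cayley transform turns them into the Poisson kernels of the polydisc. Hence \eqref{tangent} implies that $\mu_r\to\mu_0$ vaguely. Writing $v_{d-1}$ for the volume of the unit ball of $\R^{d-1}$, we obtain
\[
\lim_{r\to0+}\frac{\mu(B(x,r))}{v_{d-1}r^{d-1}}=\frac{2\pi}{|\nabla\ph(e^{ix})|}.
\]
A Lipschitz graph of dimension $d-1$ has density one at almost all of its points. By differentiation of measures, the last expression is therefore the density of $\mu$ with respect to $\HH^{d-1}$ at almost every point of the graph that lies over $Z_\omega(\ph)$. Theorem \ref{exceptional}(2) completes the proof.
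\end{proof}

\section{Level sets of carapoints in two variables}\label{models}

Models give much more regularity than Theorem \ref{exceptional}(2). A real function $\ga$ on a compact set $F\subset\R$ is \emph{operator Lipschitz} if
\[
\|\ga(A)-\ga(B)\|\leq C\|A-B\|
\]
for all self-adjoint operators $A,B$ with spectra in $F$.

We need two standard facts, for which see \cite[Chapters 2 and 3]{AP}. First, the functions $k(s,t)=\ip{a_s}{b_t}$ on $F\times F$, where $(a_s)$ and $(b_t)$ are bounded families in a Hilbert space, form a Banach algebra under pointwise operations. The norm is the infimum of $\sup\|a_s\|\sup\|b_t\|$. We call a function defined for $s\neq t$ a \emph{multiplier} if it is the restriction of such a $k$. Second, $\ga$ is operator Lipschitz if and only if its divided difference $(\ga(s)-\ga(t))/(s-t)$ is a multiplier.

\begin{lemma}\label{mult}
Let $F\subset\R$.
\begin{enumerate}
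\item If $k$ is continuous off the diagonal of $F\times F$ and is a multiplier on a dense subset of $F$, then it is a multiplier on $F$, and the vectors $a_s,b_t$ can be taken in a separable space.
\item If $F$ and $\ga(F)$ have diameter at most $1$, then the divided difference of $\ga$ is a multiplier if and only if
\[
\kappa_\ga(s,t)=\frac{\sin\frac12(\ga(s)-\ga(t))}{\sin\frac12(s-t)}
\]
is a multiplier.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Keep the given vectors on a countable dense set $F_0$. For any other $s$, define $a_s$ and $b_s$ as weak limits along a sequence in $F_0$ that tends to $s$. Taking two successive limits gives $\ip{a_s}{b_t}=k(s,t)$ for $s\neq t$.

(2) On $[-1,1]$ the function $x^{-1}\sin\frac12x$ and its reciprocal are restrictions of functions $\chi\in C_c^\infty(\R)$. By Fourier inversion, $\chi(s-t)$ and $\chi(\ga(s)-\ga(t))$ are multipliers.
\end{proof}

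\begin{definition}
A \emph{decreasing operator Lipschitz graph} is a set
\[
\{(e^{is},e^{-i\ga(s)}):s\in F\},
\]
where $F\subset\R$ is compact, $\ga$ is operator Lipschitz on $F$, and the divided difference of $\ga$ is bounded below by a positive constant. Single points are included. A \emph{coordinate circle} is a set $\{\zeta\}\times\T$ or $\T\times\{\zeta\}$.
\end{definition}

If $\M=\M_1\oplus\M_2$ is a Hilbert space with coordinate projections $P_1,P_2$, we let $\la\in\C^2$ act on $\M$ as $\la_1P_1+\la_2P_2$, and we write $u^j=P_ju$. The spaces $\ker(1-D\tau)$ in the next theorem are of the kind that is split off in the construction of generalized models in \cite{ATY}. Here we let $\tau$ vary.

\begin{theorem}\label{levelsets}
The following are equivalent for a set $E\subset\T^2$.
\begin{enumerate}
\item $E=Z_1(\ph)$ for some analytic $\ph:\D^2\to\D$.
\item $E$ is a countable union of coordinate circles and decreasing operator Lipschitz graphs.
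\item $E=\{\tau\in\T^2:\ker(1-D\tau)\neq\{0\}\}$ for some contraction $D$ on a nonzero separable Hilbert space $\M_1\oplus\M_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2) By Agler's theorem \cite{Ag} there are a separable space $\M=\M_1\oplus\M_2$ and a map $u:\D^2\to\M$ such that
\[
1-\overline{\ph(\mu)}\ph(\la)=\sum_{j=1}^2(1-\bar\mu_j\la_j)\ip{u^j_\la}{u^j_\mu}.
\]
Let $\tau\in E$. By \eqref{julia} the vectors $u_{t\tau}$ are bounded as $t\to1-$. Choose a weak cluster point $u_\tau$. Then $w=u_\tau$ satisfies
\begin{equation}\label{halfmodel}
1-\ph(\la)=\sum_j(1-\bar\tau_j\la_j)\ip{u^j_\la}{w^j}\qquad\text{for all }\la\in\D^2 .
\end{equation}
In particular $u_\tau\neq0$. A second limit gives
\begin{equation}\label{boundarymodel}
\sum_j(1-\bar\tau_j\tau_j')\ip{u^j_{\tau'}}{u^j_\tau}=0\qquad\text{for }\tau,\tau'\in E .
\end{equation}

Conversely, suppose that a pair $(\tau,w)\in\T^2\times\M$ satisfies \eqref{halfmodel}. Then
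\[
|1-\ph(t\tau)|^2\leq(1-t)^2\|u_{t\tau}\|^2\|w\|^2\leq2(1-t)\,|1-\ph(t\tau)|\,\|w\|^2,
\]
and so $\tau\in E$. By weak compactness it follows that $E$ contains the closure of any subset on which $u_\tau$ is bounded.

If $u_\tau^2=0$, then \eqref{halfmodel} does not involve $\tau_2$, and so $\{\tau_1\}\times\T\subset E$. By \eqref{boundarymodel}, two such points with different first coordinates have orthogonal vectors $u_\tau$. Hence only countably many circles arise in this way. The same applies to the points with $u^1_\tau=0$.

Divide the remaining points into finitely many sets on which $\tau=(e^{is},e^{-i\ga})$, with $s$ and $\ga$ in intervals of length $1$. Put $v^1=e^{is/2}u_\tau^1$ and $v^2=e^{-i\ga/2}u_\tau^2$. Equation \eqref{boundarymodel} becomes
\begin{equation}\label{sines}
\sin\tfrac12(s'-s)\ip{v'^1}{v^1}=\sin\tfrac12(\ga'-\ga)\ip{v'^2}{v^2}.
\end{equation}
By separability we can divide these sets into countably many pieces, on each of which $\|v^j-e^j\|\leq\frac1{10}\|e^j\|$ for fixed nonzero vectors $e^1,e^2$. On such a piece
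\[
\ip{v'^j}{v^j}=\|e^j\|^2(1+k_j),
\]
where $k_j$ has multiplier norm less than $\frac14$. By \eqref{sines}, $\ga$ is a function of $s$ on the piece, and
\[
\kappa_\ga=\frac{\|e^1\|^2}{\|e^2\|^2}\,\frac{1+k_1}{1+k_2}.
\]
This is a multiplier, by the Neumann series. It is real, and so it lies between two positive constants. By Lemma \ref{mult} the closure of the piece is a decreasing operator Lipschitz graph, and we have seen that this closure lies in $E$.

(2)$\Rightarrow$(3) The sets in (3) are closed under countable unions, by taking direct sums. The empty set and the coordinate circles arise from one-dimensional spaces. So let $E$ be a decreasing operator Lipschitz graph, and write $\tau(s)=(e^{is},e^{-i\ga(s)})$. After subdividing $F$ we may assume, by Lemma \ref{mult}, that
\[
\kappa_\ga(s,t)=\ip{a_s}{b_t}\geq c>0\qquad(s\neq t),
\]
with bounded families in a separable space. Divide $F$ into countably many pieces $F'$ on which $a$ and $b$ have small oscillation. It is enough to find, for each piece, a contraction for which the set in (3) contains $\tau(F')$ and is contained in the closure of $\tau(F')$.

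Choose distinct $s_0,t_0\in F'$ and let $m=\kappa_\ga(s_0,t_0)$. If the oscillation is small enough, then
\[
\kappa_\ga(s,t)-m=\ip{a_s-a_{s_0}}{b_t}+\ip{a_{s_0}}{b_t-b_{t_0}}=\ip{a_s'}{b_t'}
\]
for some vectors with $\|a'_s\|^2,\|b'_t\|^2\leq c/4$. Define positive semidefinite kernels
\[
p(s,t)=\tfrac14\re\ip{a_s'+b_s'}{a_t'+b_t'},\qquad q(s,t)=\tfrac14\re\ip{a_s'-b_s'}{a_t'-b_t'} .
\]
Since $\kappa_\ga$ is real and symmetric, $\kappa_\ga=m+p-q$ off the diagonal. Moreover $|p+q|\leq m/4$. If $F'$ is a single point, take $m=1$ and $p=q=0$.

Let $G(s,t)=e^{-|s-t|}$ and put
\[
A_2=\frac{G}{\frac m2-p-q},\qquad A_1=(m+p-q)A_2 .
\]
The kernel $A_2$ is positive semidefinite by Schur's product theorem. So are
\begin{equation}\label{equivalent}
A_1-\tfrac m2A_2=G+2pA_2\qquad\text{and}\qquad\tfrac{3m}2A_2-A_1=G+2qA_2 .
\end{equation}
Thus $A_j(s,t)=\langle v^j_s,v^j_t\rangle$ for nonzero vectors in spaces $\M_j$. These spaces may be taken separable, since the kernels are obtained from $G$, $p$ and $q$ by products and countable sums. Let
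\[
u_s=e^{-is/2}v^1_s\oplus e^{i\ga(s)/2}v^2_s ,
\]
and let $\N$ be the closed span of these vectors in $\M_1\oplus\M_2$. By \eqref{equivalent}, both $P_1$ and $P_2$ are bounded below on $\N$.

The vectors $v^j_s$ satisfy \eqref{sines}, which says that
$\ip{\tau(s)u_s}{\tau(t)u_t}=\ip{u_s}{u_t}$. Hence there is a partial isometry $D$ with range $\N$ such that $D^*u_s=\tau(s)u_s$. In particular $u_s\in\ker(1-D\tau(s))$.

It remains to exclude other points. The kernel $G$ is a multiple of the reproducing kernel of the Sobolev space $W^{1,2}(\R)$, on which bounded Lipschitz functions act by multiplication. So for each Lipschitz function $g$ on $F'$ there is a $C$ such that $(C-g(s)\overline{g(t)})G(s,t)$ is positive semidefinite. The same then holds with $A_2$ in place of $G$. By \eqref{equivalent}, the formula $X_gu_s=g(s)u_s$ defines a bounded operator on $\N$. The map $g\mapsto X_g$ is a unital homomorphism. If $g_1,g_2$ are the coordinates of $\tau(s)$, then
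\[
D^*=P_1X_{g_1}+P_2X_{g_2}\quad\text{on }\N .
\]
Suppose that $\zeta\in\T^2$ and $D\zeta u=u$. Then $u\in\N$, and $D^*u=\zeta u$ because $\|D\zeta u\|=\|\zeta u\|$. Thus $P_j(X_{g_j}-\zeta_j)u=0$, and so $X_{g_j}u=\zeta_ju$ for $j=1,2$. If $\zeta$ is not in the closure of $\tau(F')$, there are Lipschitz functions $h_j$ on $F'$ with $\sum h_j(g_j-\zeta_j)=1$. It follows that $u=0$.

(3)$\Rightarrow$(1) Let $(e_n)$ be an orthonormal basis and put
\[
f(\la)=\sum_n2^{-n}\ip{(1+D\la)(1-D\la)^{-1}e_n}{e_n}.
\]
Then $\re f>0$ on $\D^2$. Let $Q_\tau$ be the projection onto $\ker(1-D\tau)$. By the mean ergodic theorem,
\[
\lim_{t\to1-}(1-t)f(t\tau)=2\sum_n2^{-n}\|Q_\tau e_n\|^2 .
\]
Lemma \ref{residue} shows that $\ph=(f-1)/(f+1)$ has $Z_1(\ph)=E$.
\end{proof}

\section{Operator Lipschitz functions on sets of positive measure}\label{dini}

Peller \cite{Pel} showed that an operator Lipschitz function on the line belongs locally to the Besov space $B^1_{1,1}$. A sufficient condition was given by Arazy, Barton and Friedman \cite{ABF}. We adapt both results to arbitrary compact sets, and find that the gap between them closes if null sets are ignored.

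\begin{theorem}\label{lusin}
Let $\ga:\R\to\R$ be Lipschitz and let $E\subset\R$ be measurable. The following are equivalent.
\begin{enumerate}
\item $J_\ga<\infty$ almost everywhere on $E$.
\item Almost all of $E$ is covered by countably many compact sets on each of which $\ga$ is operator Lipschitz.
\end{enumerate}
\end{theorem}

Note that $\beta_\ga$ is bounded, and that $J_\ga(s)$ is subadditive in $\ga$. By Fatou's lemma, $J_\ga(s)$ is jointly lower semicontinuous in $s$ and $\ga$, for locally uniform convergence of $\ga$. We shall use Marcinkiewicz's theorem \cite[Chapter I]{Ste}: if $F$ is closed and $\delta(x)=\dist(x,F)$, then
\begin{equation}\label{marc}
\int\frac{\min(\delta(x),1)}{|x-s|^2}\,dx<\infty\qquad\text{for almost every }s\in F .
\end{equation}

\begin{lemma}\label{poisson}
For almost every $s$ with $J_\ga(s)<\infty$,
\begin{equation}\label{area}
\int_0^1\!\!\int_\R\frac{\beta_\ga(x,y)}{|x+iy-s|^2}\,dx\,dy<\infty .
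\end{equation}
\end{lemma}

\begin{proof}
Let $F_0$ be a compact set on which $J_\ga$ is bounded. By the density theorem, almost all of $F_0$ is covered by countably many compact sets $F$ with the following property: for some $r_0<\frac13$,
\[
|F_0\cap[s-r,s+r]|\geq r\qquad\text{for }s\in F,\ r<r_0 .
\]
It suffices to prove \eqref{area} almost everywhere on such an $F$. Let $\delta=\dist(\cdot,F)$. The region $y\geq r_0$ gives a finite contribution. So does the region $y\leq\delta(x)$, for almost every $s\in F$, by \eqref{marc}.

Let $\Omega$ be the remaining region, $\delta(x)<y<r_0$. Since $\beta_\ga(x,y)\leq9\beta_\ga(t,3y)$ for $|t-x|\leq2y$, on $\Omega$ we have
\[
\beta_\ga(x,y)\leq\frac9y\int_{F_0\cap[x-2y,x+2y]}\beta_\ga(t,3y)\,dt .
\]
The integral over $s\in\R$ of the contribution of $\Omega$ to \eqref{area} is therefore
\[
\pi\iint_\Omega\beta_\ga(x,y)\,\frac{dx\,dy}y\leq36\pi\int_{F_0}J_\ga<\infty .\qedhere
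\]
\end{proof}

We use a pseudoanalytic extension in the sense of Dyn'kin \cite{Dyn}. Fix an even smooth function $\eta\geq0$, supported in $[-1,1]$ and with integral one, and put
\begin{equation}\label{extension}
\Gamma(x+iy)=\int\ga(x+yt)\big(\eta(t)-i\eta'(t)\big)\,dt .
\end{equation}
This is a Lipschitz extension of $\ga$ to $\C$, smooth off $\R$, and
\begin{equation}\label{imGamma}
\im\Gamma(x+iy)=y\int\ga'(x+yt)\eta(t)\,dt .
\end{equation}
We have $\bar\partial\Gamma=y^{-1}\int\ga(x+yt)\theta(t)\,dt$ for a fixed smooth $\theta$ supported in $[-1,1]$. This expression vanishes when $\ga$ is affine, since $\Gamma$ is then analytic. Hence
\begin{equation}\label{dbar}
|\bar\partial\Gamma(x+iy)|\leq C\beta_\ga(x,|y|).
\end{equation}

\begin{proof}[Proof of Theorem {\rm\ref{lusin}}]
(1)$\Rightarrow$(2) Fix $N$. Let $\chi$ be a smooth function with compact support in the strip $|y|<1$, equal to $1$ near $[-N,N]$, and let $w=\bar\partial(\chi\Gamma)$. By the Cauchy--Pompeiu formula, for distinct $s,t\in[-N,N]$,
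\[
\frac{\ga(s)-\ga(t)}{s-t}=-\frac1\pi\int_\C\frac{w(\zeta)\,dA(\zeta)}{(s-\zeta)(t-\zeta)} .
\]
The right side is an inner product in $L^2(|w|\,dA)$. So $\ga$ is operator Lipschitz on each of the compact sets
\[
\Big\{s\in[-N,N]:\int_\C\frac{|w(\zeta)|\,dA(\zeta)}{|s-\zeta|^2}\leq n\Big\},\qquad n=1,2,\dots .
\]
By \eqref{dbar} and Lemma \ref{poisson} these sets cover almost all of $E\cap[-N,N]$.

(2)$\Rightarrow$(1) Let $\ga$ be operator Lipschitz on a compact set $F$ with convex hull $I$. After scaling we may assume that its divided difference on $F$ is $\ip{a_s}{b_t}$ with $\|a_s\|,\|b_t\|\leq1$. Let $g$ be the continuous function that agrees with $\ga$ on $F$, is affine on the bounded complementary intervals and is constant on the unbounded ones. We claim that
\begin{equation}\label{besov}
\int_\R J_g\leq C(1+|I|),
\end{equation}
with an absolute constant $C$. This will suffice. Indeed $|\ga-g|\leq C\delta$, where $\delta=\dist(\cdot,F)$, so $J_{\ga-g}<\infty$ almost everywhere on $F$ by \eqref{marc}.

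By lower semicontinuity it is enough to prove \eqref{besov} for finite $F$. Fix a nonzero real smooth function $\psi$, supported in $[1,2]$ and with integral zero. Let $k$ be the divided difference of $g$ and put
\[
\Lambda(s,r)=\iint k(s+rx,s-ry)\psi(x)\psi(y)\,dx\,dy=\int g'(s+rt)\Theta(t)\,dt,
\]
where
\[
\Theta(t)=\iint_{-y<t<x}\frac{\psi(x)\psi(y)}{x+y}\,dx\,dy .
\]
The function $\Theta$ is real, even, smooth and supported in $[-2,2]$, and it has integral zero. It is not the zero function, because
$\Theta(0)=\int_0^\infty\big(\int\psi(x)e^{-xt}dx\big)^2dt>0$.

If $\delta(s)>2r$, then $g$ is affine on $[s-2r,s+2r]$, and so $\Lambda(s,r)=0$. Extend $a$ and $b$ to $\R$ by taking their values at a nearest point of $F$ where $\delta\leq4$, and zero elsewhere. Let $\delta(s)\leq2r\leq2$ and $x,y\in[1,2]$. The points $p=s+rx$ and $q=s-ry$ are at least $2r$ apart, and
\[
|k(p,q)-\ip{a_p}{b_q}|\leq C\,\frac{\delta(p)+\delta(q)}r .
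\]
When $\delta(p)+\delta(q)\leq r$ this follows from $|g'|\leq1$. Otherwise it holds because both terms on the left have modulus at most $1$. Consequently
\[
|\Lambda(s,r)|\leq\Big\|\int a_{s+rx}\psi(x)\,dx\Big\|\,\Big\|\int b_{s-ry}\psi(y)\,dy\Big\|+\frac C{r^2}\int_{s-2r}^{s+2r}\delta .
\]
Integrate with respect to $ds\,dr/r$ over the region $\delta(s)\leq2r\leq2$. By the Cauchy--Schwarz inequality and Plancherel's theorem, the first term contributes at most $C\|a\|_{L^2}\|b\|_{L^2}\leq C(1+|I|)$. The second contributes at most
\[
C\int_{0<\delta(p)\leq4}\delta(p)\int_{\delta(p)/4}^\infty\frac{dr}{r^2}\,dp\leq C(1+|I|).
\]
For $r\geq1$ we use the bound $\|\Lambda(\cdot,r)\|_{L^1}\leq C\|g'\|_{L^1}\leq C|I|$. Altogether,
\begin{equation}\label{coefficients}
\int_0^\infty\!\!\int_\R|\Lambda(s,r)|\min(1,r^{-1})\,\frac{ds\,dr}r\leq C(1+|I|).
\end{equation}

Let $\Xi$ be the compactly supported primitive of $\Theta$, and let $\Xi_{s,r}(x)=\Xi((x-s)/r)$. Calder\'on's reproducing formula gives
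\begin{equation}\label{calderon}
g'=c\lim_{\eps\to0}\int_\eps^{1/\eps}\!\!\int_\R\Lambda(s,r)\,\Xi_{s,r}'\,\frac{ds\,dr}r\qquad\text{in }L^2(\R),
\end{equation}
so suitable primitives converge to $g$ locally uniformly. The number $\beta_{\Xi_{s,r}}(x,t)$ is at most $C\min(t/r^2,r/t^2)$, and it vanishes when $|x-s|>2r+t$. Therefore
\[
\int_\R J_{\Xi_{s,r}}\leq C\min(1,r^{-1}).
\]
Now \eqref{besov} follows from \eqref{coefficients} and \eqref{calderon}, by subadditivity and lower semicontinuity.
\end{proof}

\section{Limits along curves and peak sets}\label{peaksets}

\begin{definition}\label{ascending}
An \emph{ascending curve} is a nonconstant map $\ga:\R\to\R^d$ such that each coordinate is either constant or increasing and bi-Lipschitz, and the first nonconstant coordinate is the identity. Its \emph{Dini part} is the $\sigma$-compact set
\[
\mathcal D_\ga=\{e^{i\ga(s)}:J_\ga(s)<\infty\}\subset\T^d .
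\]
\end{definition}

Here $J_\ga(s)$ is finite exactly when every $J_{\ga_j}(s)$ is finite. Nagel and Rudin \cite{NR} proved a Fatou theorem along sufficiently smooth transverse curves in smooth boundaries by attaching an almost analytic disc to the curve. We follow their plan, with Lemma \ref{poisson} in place of smoothness.

\begin{theorem}\label{fatou}
Let $\ga$ be an ascending curve with no constant coordinate, and let $f\in H^\infty(\D^d)$. Then
\[
\lim_{r\to0+}f\big(e^{i\ga(s)-r\ga'(s)}\big)
\]
exists for almost every $s$ such that $J_\ga(s)<\infty$.
\end{theorem}

\begin{proof}
Define $\Gamma:\Pi\to\Pi^d$ by applying \eqref{extension} to each coordinate, and let $G=f(e^{i\Gamma})$. By \eqref{imGamma}, $\im\Gamma_j(x+iy)\geq cy$. Cauchy's estimates and \eqref{dbar} show that the function $w(x+iy)=y\,\bar\partial G(x+iy)$ satisfies $|w|\leq C\beta_\ga(x,y)$. On the rectangle $Q=(-N,N)\times(0,1)$ put
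\[
U(z)=\frac{2i}\pi\int_Q\frac{w(\zeta)\,dA(\zeta)}{(z-\zeta)(z-\bar\zeta)} .
\]
Then $\bar\partial U=\bar\partial G$, so that $G-U$ is analytic on $Q$.

Let $s\in(-N,N)$ satisfy \eqref{area}, and let $z\to s$ nontangentially. Outside the disc $|\zeta-z|<\frac12\im z$ the integrand is dominated by the integrable function $C|w(\zeta)|/|s-\zeta|^2$. The mean of $|w|$ over that disc tends to zero by \eqref{area}. Since $w$ is bounded, the contribution of the disc tends to zero too. Thus $U$ has a nontangential limit at $s$, and $G-U$ is nontangentially bounded there.

By Lemma \ref{poisson} and Privalov's local Fatou theorem \cite[Chapter VII]{Ste}, $G$ has a nontangential limit at almost every $s$ with $J_\ga(s)<\infty$. Where $\ga$ is differentiable we have
\[
\Gamma(s+ir)=\ga(s)+ir\ga'(s)+o(r),
\]
and Cauchy's estimates finish the proof.
\end{proof}

Let $A^\perp$ be the space of measures on $\T^d$ that annihilate $A(\D^d)$. We use the following classical theorem \cite[Theorem 6.1.2]{Rud}. A compact set $K\subset\T^d$ is a peak set if and only if $|\nu|(K)=0$ for all $\nu\in A^\perp$, and this holds if and only if every continuous function on $K$ extends to a member of $A(\D^d)$.

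\begin{theorem}\label{peak}
Let $d\geq1$ and let $K\subset\T^d$ be a compact set of $\sigma$-finite $\HH^1$-measure. Then $K$ is a peak set for $A(\D^d)$ if and only if
\begin{equation}\label{criterion}
\HH^1(K\cap\mathcal D_\ga)=0\qquad\text{for every ascending curve }\ga .
\end{equation}
\end{theorem}

\begin{proof}
Suppose that $p$ peaks on $K$. The function $(1-p)^i$ has modulus between $e^{-\pi/2}$ and $e^{\pi/2}$, and its argument is $\log|1-p|$. It therefore has no limit along any path in $\D^d$ that ends in $K$. Theorem \ref{fatou} gives \eqref{criterion} when $\ga$ has no constant coordinate. For other curves, freeze the constant coordinates in $p$ and argue on the resulting polydisc of lower dimension.

For the converse, assume \eqref{criterion} and let $\nu\in A^\perp$. We prove that $|\nu|(K)=0$ by induction on $d$. The case $d=1$ is the theorem of F. and M. Riesz.

Let $d\geq2$, and let $\pi$ be the projection onto a nonempty proper subset of the coordinates. If $P$ is a peak set in the range of $\pi$, then
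\begin{equation}\label{fibres}
\nu|_{\pi^{-1}(P)}\in A^\perp\qquad\text{and}\qquad|\nu|\big(K\cap\pi^{-1}(P)\big)=0 .
\end{equation}
The first statement follows on multiplying $\nu$ by the powers of a peak function. Since $P$ is an interpolation set, the restricted measure annihilates every product of a function in $C(P)$ and a polynomial in the remaining variables. When we disintegrate it over $P$, almost every fiber measure thus annihilates the polydisc algebra of the fiber. The sections of $K$ inherit \eqref{criterion}, so the second statement follows from the inductive hypothesis.

\emph{The case $d=2$.} We first show that $\rho(K)=0$ for every probability measure $\rho$ on $\T^2$ that represents evaluation at the origin. Let $\tilde\rho$ and $\tilde K$ be the images of $\rho$ and $K$ under the reflection $(\tau_1,\tau_2)\mapsto(\tau_1,\bar\tau_2)$. The Fourier coefficients of $\tilde\rho$ vanish at all $(m,n)$ with $mn<0$. Its Poisson integral is therefore pluriharmonic, and so it has the form \eqref{clark} with $\omega=1$ for some $\ph$.

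Suppose that $\tilde\rho(\tilde K)>0$. By Theorem \ref{measure}, $\tilde K\cap Z_1(\ph)$ has positive length. By Theorem \ref{levelsets}, $K$ then meets in positive length either a coordinate circle or a set
\[
\{(e^{is},e^{ig(s)}):s\in F\},
\]
where $g$ is increasing, bi-Lipschitz and operator Lipschitz on $F$. A coordinate circle is the Dini part of an ascending curve. In the other case, extend $g$ to an increasing bi-Lipschitz function on $\R$. Then $J_g<\infty$ almost everywhere on $F$, by Theorem \ref{lusin}. Both cases contradict \eqref{criterion}.

The passage from $\rho$ to $\nu$ follows the decomposition of annihilating measures due to Cole and Bekken \cite{Bek}; we include the details. Compact null sets in $\T$ are peak sets. By \eqref{fibres} we may therefore remove from $\nu$ the parts that lie over $\sigma$-compact null sets in either coordinate. So we may assume that both marginals of $|\nu|$ are absolutely continuous.

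For a real continuous function $\chi$ on $\T^2$, the Hahn--Banach theorem gives
\[
\max_\rho\int\chi\,d\rho=\inf\{\re f(0):f\in A(\D^2),\ \re f\geq\chi\}.
\]
Let $\chi$ decrease to the indicator function of $K$. The left side tends to zero by Dini's theorem. Hence there are $f_n\in A(\D^2)$ such that $\re f_n\geq0$ everywhere, $\re f_n\geq n$ on $K$, and $f_n(0)\to0$. The functions $p_n=f_n/(1+f_n)$ are bounded by $1$. They tend to $1$ on $K$, and to $0$ locally uniformly on $\D^2$.

Fix a polynomial $q$ and an integer $N\geq1$. Removal of the first $N$ Taylor terms in each variable gives
\[
qp_n=(\la_1\la_2)^Nh_n+\sum_{k<N}\la_1^k\,\alpha_{n,k}(\la_2)+\sum_{k<N}\la_2^k\,\alpha'_{n,k}(\la_1).
\]
Here $h_n\in A(\D^2)$, and the functions $\alpha_{n,k}$ and $\alpha'_{n,k}$ tend to zero weak-$*$ in $L^\infty(\T)$ as $n\to\infty$. Since the marginals of $|\nu|$ are absolutely continuous,
\[
\int(\bar\la_1\bar\la_2)^Nq\,p_n\,d\nu\to0 .
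\]
Trigonometric polynomials are dense in $L^1(|\nu|)$, so $\int hp_n\,d\nu\to0$ for every $h\in L^1(|\nu|)$. Taking $h$ supported on $K$, we conclude that $|\nu|(K)=0$.

\emph{The case $d\geq3$.} Let $\mu$ be the restriction of $|\nu|$ to $K$. By \eqref{fibres}, its one-dimensional marginals are absolutely continuous. Fix $j\geq2$ and let $\pi(\tau)=(\tau_1,\tau_j)$. The set $\pi(K)$ has $\sigma$-finite length. By exhaustion there is a countable union $S$ of Dini parts in $\T^2$ such that $\pi(K)\setminus S$ meets every Dini part in length zero.

By the case $d=2$, every compact subset of $\pi(K)\setminus S$ is a peak set. It follows from \eqref{fibres} that $\pi_*\mu$ is concentrated on $S$. This measure gives no mass to coordinate circles, so it is concentrated on the Dini parts of countably many curves $(s,g(s))$ with $g$ increasing and bi-Lipschitz.

Combine these functions $g$, and their translates by multiples of $2\pi$, for $j=2,\dots,d$. We find that $\mu$ is concentrated on countably many sets $K\cap\mathcal D_\ga$ with $\ga_1(s)=s$. By \eqref{criterion}, each of these projects to a null set in the first coordinate. Since the first marginal of $\mu$ is absolutely continuous, $\mu=0$.
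\end{proof}

It follows that Theorem \ref{fatou} is sharp for every curve.

\begin{corollary}\label{nofatou}
Let $\ga$ be an ascending curve.
\begin{enumerate}
\item For a compact set $F\subset\R$, the set $e^{i\ga(F)}$ is a peak set if and only if $J_\ga=\infty$ almost everywhere on $F$.
\item There is an $f\in H^\infty(\D^d)$ which, for almost every $s$ with $J_\ga(s)=\infty$, has no limit along any path in $\D^d$ ending at $e^{i\ga(s)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Necessity is contained in Theorem \ref{peak}. If the set is not a peak set, it meets some $\mathcal D_{\tilde\ga}$ in positive length. Then $\tilde\ga$ has the same constant coordinates as $\ga$. After translations, $\tilde\ga$ agrees with $\ga$ on a subset of $F$ of positive measure on which $J_{\tilde\ga}<\infty$. Condition (2) of Theorem \ref{lusin} depends only on the values taken on that subset, so $J_\ga<\infty$ almost everywhere on it.

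(2) Exhaust $\{J_\ga=\infty\}$, up to a null set, by compact subsets $F_n$. Let $p_n$ peak on $K_n=e^{i\ga(F_n)}$, and put
\[
f=\sum_n100^{-n}(1-p_n)^i .
\]
Consider a path ending at $\tau\in\bigcup K_n$, and let $n$ be the least index with $\tau\in K_n$. The earlier terms have limits along the path. The $n$th term has limiting oscillation at least $2e^{-\pi/2}100^{-n}$. The sum of the later terms has oscillation at most $2e^{\pi/2}100^{-n}/99$, which is smaller.
\end{proof}

Finally, the divergence of $J_\ga$ can occur on continuously differentiable curves. The construction is akin to Rudin's examples of infinite radial variation \cite{Rud55}.

\begin{example}
There are orientation-preserving $C^1$ diffeomorphisms of $\T$, arbitrarily close to the identity in the $C^1$ norm, whose graphs are peak sets for $A(\D^2)$.
\end{example}

\begin{proof}
For a continuous $2\pi$-periodic complex function $w$ with primitive $W$, write $\mathcal Jw=J_W$. Consider
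\[
w(s)=\prod_{k=1}^n\exp\big(in^{-1/2}\cos N_ks\big),
\]
where $2\leq N_1<\dots<N_n$ are integers. Fix $n$ and $k$, and let all the ratios $N_{j+1}/N_j$ tend to infinity, with $s$ varying arbitrarily. Every weak-$*$ cluster point of the functions $t\mapsto w(s+t/N_k)$ has the form
\[
b\exp\big(in^{-1/2}\cos(t+t_0)\big),\qquad1\geq|b|\geq\big(1-\tfrac1{2n}\big)^n\geq\tfrac12,
\]
because the earlier factors become constant and the later ones are replaced by their means. On $[-2,2]$ this function has a primitive
\[
b\big(t+in^{-1/2}\sin(t+t_0)\big)+O(1/n).
\]
So if $n$ is large and the ratios are large enough, then $\beta_W(s,r)\geq cn^{-1/2}$ for all $s$, all $k$ and $1/N_k\leq r\leq2/N_k$, with an absolute constant $c$. Thus $|w|=1$ while $\mathcal Jw\geq c\sqrt n$ everywhere.

For each $M$, the set of $w$ such that $\mathcal Jw(s)\leq M$ for some $s$ is closed in the uniform norm. It has empty interior, since $\mathcal J$ is bounded on each trigonometric polynomial and we may add small multiples of the functions just constructed. By Baire's theorem there is a $w$ with $\mathcal Jw\equiv\infty$.

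For each $s$ there is at most one real $t$ such that $\mathcal J(\re w+t\im w)(s)<\infty$. By Fubini's theorem there is therefore a real continuous periodic function $w_0$, which we may take to have mean zero, with $\mathcal Jw_0=\infty$ almost everywhere. For small $\eps>0$ put
\[
g(s)=s+\eps\int_0^sw_0 .
\]
The map $e^{is}\mapsto e^{ig(s)}$ has the required properties, by Corollary \ref{nofatou}(1).
\end{proof}

By Theorem \ref{lusin}, the same $g$ is a $C^1$ function that is not operator Lipschitz on any compact set of positive measure.

\end{document}
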